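\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim*}{Claim}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title{Solvable subgroups of stable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
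We prove that the solvable subgroups of a stable group have bounded derived length. It follows that locally solvable subgroups of stable groups are solvable, and that the solvable radical of a stable group is solvable and definable.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the derived length of solvable subgroups in a stable group.

We fix a complete stable theory $T$ and work in a large saturated model $\C$ of $T^{\mathrm{eq}}$. Definable sets may use parameters, and type definable sets use a small set of parameters. A \emph{stable group} is a group definable in a model of a stable theory. Its subgroups are not assumed definable unless we say so. We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. The books \cite{Po} and \cite{Wa} contain the background that we use.

\begin{defn}
The \emph{solvable radical} $\Rad(S)$ of a group $S$ is the union of its solvable normal subgroups.
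\end{defn}

The radical is a locally solvable normal subgroup, but in general it is not solvable. For linear groups it is, by a classical theorem.

\begin{thm}\label{thm:Zass}\cite{Za}
For every $n$ there is $d$ such that, for every field $k$, each solvable subgroup of $\GL_n(k)$ has derived length at most $d$.
\end{thm}

In a stable group, the role of the Zariski topology is played by the following form of the Baldwin--Saxl condition.

\begin{fact}[The chain condition]\label{fact:icc}\cite{BS}, \cite[Chapter 1]{Po}
For a uniformly definable family of subgroups of a stable group there is $n$ such that every intersection of members of the family is an intersection of at most $n$ of them, and every chain of such intersections has length at most $n$.
\end{fact}

In particular, centralizers and fixed point sets of arbitrary sets are definable, and so is any intersection of conjugates of a definable subgroup. Also, if $B$ is definable and $B^g\le B$, then $B^g=B$.

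Several properties of linear groups follow from the chain condition on centralizers alone. For instance, it makes the Fitting subgroup nilpotent \cite{DW}, and it controls periodic solvable subgroups.

\begin{thm}\cite{BH,Kh}
A periodic locally solvable group with the descending chain condition on centralizers is solvable. If its chains of centralizers have length at most $n$, then its derived length is bounded in terms of $n$.
\end{thm}

Without periodicity, centralizers do not bound the derived length (Example \ref{exa:free}). Nor are solvable stable groups close to being linear, since every free solvable group embeds in an $\omega$-stable one \cite{MR}. Even the case of normal subgroups is a well-known problem.

\begin{question}\label{q:rad}
Is the solvable radical of a stable group solvable?
\end{question}

Baudisch \cite{Bau} gave a positive answer for superstable groups. Hempel and Karhum\"aki \cite{HK} recently treated pseudo-finite groups with a chain condition on centralizers up to finite index, and they record Question \ref{q:rad} as open. We prove the full analogue of Theorem \ref{thm:Zass}, with no assumption of normality, periodicity or rank.

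\begin{thm}\label{thm:main}
For every stable group $G$ there is $d<\omega$ such that each solvable subgroup of $G$ has derived length at most $d$.
\end{thm}

This answers Question \ref{q:rad}. It also shows that locally solvable subgroups are solvable, and that maximal solvable subgroups exist and are uniformly definable (Corollary \ref{cor:main}).

In Section \ref{sec:critical} we show that a counterexample would produce a type definable group $E$ with no solvable quotients and a dense radical. We call such a group critical.

In Section \ref{sec:AS} we use the chain condition to show that certain operators $g-1$ have large image. The idea of intersecting multiples of such an image comes from Scanlon's proof that stable fields are Artin--Schreier closed; see \cite{KSW}, and \cite{Mi} for an adaptation to difference fields. We deduce that a critical group has no non-trivial representation in a definable ring.

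In Section \ref{sec:modules} we prove that $(y-1)V=[V,E]$ for generic $y\in E$ and every definable $E$-module $V$.

In Section \ref{sec:conj} we deduce that $y$ is conjugate to $y^2$ and to $y^{-2}$, and that the conjugating elements are themselves conjugate to $y$. This is impossible in a stable group.

Section \ref{sec:cons} contains consequences and examples.

\section{Critical groups}\label{sec:critical}

Homomorphisms from type definable groups, and actions of such groups, are always understood to be relatively definable. A type definable group is \emph{connected} if it has no proper relatively definable subgroup of finite index.

\begin{fact}\label{fact:td}\cite[Chapter 5]{Po}, \cite{Wa}
Let $E$ be a type definable group.
\begin{enumerate}
\item $E$ is an intersection of definable subgroups of some definable group $G$. Each relatively definable subgroup of $E$ is the trace on $E$ of a definable subgroup of $G$.
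\item The intersection $E^0$ of the relatively definable subgroups of finite index is type definable and connected.
\item If $E$ is connected, it has a unique global generic type $p$. This type is definable, and invariant under translations on both sides and under inversion. A relatively definable subset of $E$ belongs to $p$ if and only if finitely many of its left translates cover $E$.
\end{enumerate}
\end{fact}

We call $y$ \emph{generic} if it realizes $p$ over the parameters in use. A homomorphism maps generic elements to generic elements of its image.

Suppose $E$ acts by automorphisms on a definable group or ring $V$. By (1) and compactness, the action extends to a definable group containing $E$. So the image of $E$ lies in a definable group of automorphisms of $V$. An \emph{$E$-module} is a definable abelian group, written additively, on which $E$ acts on the left. We insist that modules be definable, and not just type definable, so that the chain condition applies to the subgroups $(g-1)V$.

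For an abelian subgroup $A$ of a definable group $G$, put $\widetilde A=Z(C_G(A))$. This is a definable abelian group which contains $A$ and is normalized by $N_G(A)$. The next three lemmas are standard.

\begin{lem}\label{lem:env}
Let $L$ be a solvable subgroup, of derived length at most $d$, of a group $G$ definable in a model of $T$. Then $L$ lies in a definable solvable subgroup of derived length at most $d$ which is normalized by $N_G(L)$. The defining formula, up to its parameters, depends only on $G$ and $d$.
\end{lem}

\begin{proof}
We use induction on $d$, treating a uniformly definable family of groups $G$ at once. Let $A=L^{(d-1)}$. By the chain condition, $\widetilde A$ belongs to a fixed uniformly definable family. Apply the induction hypothesis to the image of $L$ in $N_G(\widetilde A)/\widetilde A$.
\end{proof}

\begin{lem}\label{lem:generic}
Let $E$ be connected and let $(H_y)_{y\in E}$ be a uniformly definable family of subgroups of a definable group, all over a small model $M$. Put
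\[
H_p=\{v\mid v\in H_y\text{ for }y\text{ generic over }Mv\}.
\]
Then $H_p$ is an $M$-definable subgroup, and $H_p\le H_y$ for every $y$ generic over $M$.
\end{lem}

\begin{proof}
The first assertion holds because $p$ is definable. Let $y=y_0,y_1,\dots$ be a Morley sequence of $p$ over $M$. It is an indiscernible set. So by the chain condition there is $n$ such that any $n$ of the groups $H_{y_i}$ have the same intersection as all of them. An element of $H_p$ lies in all but finitely many $H_{y_i}$, hence in $H_{y_0}$.
\end{proof}

Call a subgroup of $E$ \emph{dense} if no proper relatively definable subgroup contains it.

\begin{lem}\label{lem:dense}
Let $E$ be connected and $H\le E$ dense. If a definable set $X$ contains a coset $uH$ with $u\in E$, then $X$ contains the generic elements of $E$.
\end{lem}

\begin{proof}
We may assume $u=1$. Let $\varphi(x;z)$ say that $zx\in X$, where $x,z$ range over a definable group containing $E$. The global $\varphi$-types which are finitely satisfiable in $H$ form a non-empty closed set, invariant under left translation by $H$. By stability this set has finitely many points of maximal Cantor--Bendixson rank. Let $q$ be one of them.

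The stabilizer $K$ of $q$ in $E$ is relatively definable, and $[H:H\cap K]$ is finite. Let $K_1=\bigcap_{h\in H}K^h$. This is a finite intersection, so $HK_1$ is a subgroup which is a finite union of cosets of $K_1$. By density $HK_1=E$, and by connectedness $K=E$.

Now $q$ contains the formula $x\in X$, so it contains $ex\in X$ for all $e\in E$. As $q$ is finitely satisfiable in $E$, no finitely many translates of $E\setminus X$ cover $E$.
\end{proof}

\begin{defn}
A non-trivial type definable group $E$ is \emph{critical} if
\begin{enumerate}
\item[(C1)] no proper relatively definable normal subgroup of $E$ has a virtually solvable quotient, and
\item[(C2)] $\Rad(E)$ is dense in $E$.
\end{enumerate}
\end{defn}

A critical group is connected. Its image under a homomorphism into a definable group is trivial or critical. In particular, such an image is trivial as soon as it is solvable.

\begin{prop}\label{prop:exist}
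If Theorem \ref{thm:main} fails for a group $G$ definable in a model of $T$, then there is a critical group.
\end{prop}

\begin{proof}
Let $S_n\le G$ be solvable of derived length at least $n$. Let $S$ be a non-principal ultraproduct of the $S_n$, viewed in the corresponding ultrapower of the model. It is not solvable.

We claim that $\Rad(S)$ is not solvable either. Otherwise Lemma \ref{lem:env} gives a definable group $F$ in the ultrapower with $F\cap S=\Rad(S)$. Every non-trivial quotient of $S_n$ has a non-trivial abelian normal subgroup. So by {\L}o\'s's theorem there is $x\in S\setminus F$ whose $S$-conjugates commute with each other modulo $F\cap S$. Then $x\in\Rad(S)$, a contradiction.

Embed the ultrapower in $\C$, and from now on write $G$ for $G(\C)$. Let $E_1$ be the intersection of the definable subgroups of $G$ containing $\Rad(S)$. It is type definable by the chain condition. Each solvable normal subgroup of $S$ lies in a definable solvable group normalized by $S$, hence by $E_1$. Therefore $\Rad(E_1)$ contains $\Rad(S)$, so it is dense in $E_1$ and not solvable. A virtually solvable group has solvable radical, so $E_1$ is not virtually solvable.

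Let $\mathcal N$ be the family of relatively definable normal subgroups of $E_1$ with virtually solvable quotient, and let $E=\bigcap\mathcal N$. The family is closed under finite intersections, and $E$ is type definable by the chain condition. By compactness, every definable set containing $E$ contains a member of $\mathcal N$. In particular $E\ne1$.

Given a relatively definable subgroup $K$ of $E$, write $K=E\cap K_1$ with $K_1\le G$ definable. Put $K_2=\bigcap_{e\in E_1}K_1^e$, a finite intersection, and $\bar G=N_G(K_2)/K_2$.

For (C1), suppose that $K$ is normal in $E$ and $E/K$ is virtually solvable. Then the image of $E$ in $\bar G$ is virtually solvable. By Lemma \ref{lem:env} it lies in a definable virtually solvable subgroup. That subgroup contains the image of a member of $\mathcal N$, so the image of $E_1$ is virtually solvable. Thus $E_1\cap K_2\in\mathcal N$ and $K=E$.

For (C2), suppose that $\Rad(E)\le K$. As $\Rad(E)$ is normal in $E_1$, it lies in $K_2$. For a solvable normal subgroup $L$ of $E_1$ we have $[L,E]\le L\cap E\le K_2$. So in $\bar G$ the image of $E$ is centralized by $\Rad(E_1)$, and hence by $E_1$. Thus $E/(E\cap K_2)$ is abelian, and $K=E$ by (C1).
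\end{proof}

It remains to show that critical groups do not exist. We begin with their simplest properties.

\begin{lem}\label{lem:basic}
Let $E$ be critical.
\begin{enumerate}
\item If $x\in E$ and $[x,E]\le Z(E)$, then $x\in Z(E)$. If $v$ lies in an $E$-module and $E$ fixes $(e-1)v$ for all $e\in E$, then $E$ fixes $v$.
\item Every homomorphism $E\to\GL_n(k)$, with $k$ a definable field, is trivial.
\item $E$ has a connected type definable normal subgroup $F$ which is not central and satisfies $F'\le Z(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The maps $e\mapsto[x,e]$ and $e\mapsto(e-1)v$ are homomorphisms to abelian groups.

(2) By Theorem \ref{thm:Zass} the image of $\Rad(E)$ is solvable, so it lies in a definable solvable group. By (C2) so does the image of $E$.

(3) Let $Z=Z(E)$. It is a proper relatively definable subgroup, so it does not contain $\Rad(E)$. Hence there is a normal subgroup $L\not\le Z$ with $L'\le Z$. Applying Lemma \ref{lem:env} modulo the centralizer of $E$, we may take $L$ relatively definable. Let $F=L^0$. If $F\le Z$, then $LZ/Z$ is finite by compactness. The connected group $E$ centralizes it, and (1) gives $L\le Z$, which is false.
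\end{proof}

\section{An Artin--Schreier type lemma}\label{sec:AS}

The following use of the chain condition drives the whole proof.

\begin{lem}\label{lem:AS}
Let $G$ be a definable group of automorphisms of a definable abelian group $V$. There is $n_0$ with the following property. If $g,a\in G$ and the conjugates $a_m=g^{-m}ag^m$ $(m\ge0)$ commute with each other, then for some $n\le n_0$,
\[
\prod_{0\le l<m\le n}(a_m-a_l)\,V\subseteq(g-1)V.
\]
\end{lem}

\begin{proof}
Let $W=(g-1)V$ and $W_i=a^{-i}W$. These groups belong to a fixed uniformly definable family. So $\bigcap_{i<n}W_i\subseteq W_n$ for some $n$ below a fixed bound $n_0$.

The matrix $(a_m^i)_{0\le i,m\le n}$ has entries in a commutative ring of endomorphisms of $V$. Its determinant $\Delta$ is the product in the statement. Let $s_0,\dots,s_n$ be the cofactors of the row $i=n$. Then $\sum_m a_m^is_m$ equals $0$ for $i<n$ and $\Delta$ for $i=n$.

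Given $v\in V$, put $w=\sum_m g^ms_mv$. As $(g^m-1)V\subseteq W$,
\[
a^iw=\sum_m g^ma_m^is_mv\equiv\sum_m a_m^is_mv\pmod W.
\]
So $w\in W_i$ for all $i<n$. Hence $w\in W_n$, which says that $\Delta v\in W$.
\end{proof}

\begin{lem}\label{lem:log}
Suppose a connected type definable group $A$ acts on a definable field $K$, with non-trivial abelian image. Let $k=\Fix(A)$. Then there is $z\in K\setminus k$ such that $\tau z-z\in k$ for all $\tau\in A$.
\end{lem}

\begin{proof}
An element of $K$ which is algebraic over $k$ has a finite orbit, so it lies in $k$ by connectedness. Let $K_1$ be minimal among the fields $\Fix(B)\neq k$ with $B\le A$. It is definable and $A$-invariant. Choose $\sigma\in A$ acting non-trivially on $K_1$. By minimality, the fixed field of $\sigma$ in $K_1$ is $k$.

Take $a\in K_1\setminus k$. It is transcendental over $k$, so its $\sigma$-orbit is infinite. Apply Lemma \ref{lem:AS} to the additive group of $K_1$, with $g=\sigma$ and with multiplication by $a$. The product in that lemma is multiplication by a non-zero element, so $(\sigma-1)K_1=K_1$.

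Choose $z\in K_1$ with $\sigma z=z+1$. For $\tau\in A$, the element $\tau z-z$ of $K_1$ is fixed by $\sigma$, so it lies in $k$.
\end{proof}

\begin{prop}\label{prop:field}
Every action of a critical group $E$ by automorphisms of a definable field is trivial.
\end{prop}

\begin{proof}
Suppose not. Among the fixed fields of normal subgroups of $E$, choose a minimal one $K$ on which $E$ acts non-trivially. Replace $E$ by its image in the automorphism group of $K$.

Then $E$ has a non-trivial connected abelian normal subgroup $A$. Indeed, take $F$ as in Lemma \ref{lem:basic}(3). If $F$ is abelian, let $A=F$. Otherwise let $A$ be the image of the homomorphism $f\mapsto[x,f]$ from $F$ to $Z(E)$, for some $x\in F\setminus Z(F)$.

By minimality of $K$, the group $E$ fixes $k=\Fix(A)$ pointwise. Consider the $E$-invariant $k$-space
\[
X=\{z\in K\mid \tau z-z\in k\text{ for all }\tau\in A\}.
\]
By the chain condition $k=\Fix(\tau_1,\dots,\tau_n)$ for some $\tau_i\in A$. The linear map $z\mapsto(\tau_iz-z)_i$ from $X$ to $k^n$ has kernel $k$, so $X$ is finite dimensional. By Lemma \ref{lem:basic}(2), $E$ acts trivially on $X$. Hence $X=k$, contrary to Lemma \ref{lem:log}.
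\end{proof}

To pass from fields to rings we use the following.

\begin{fact}\label{fact:ring}\cite{BR,CR}
If $R$ is a stable ring with identity, then its Jacobson radical $J(R)$ is nilpotent, and $R/J(R)$ is a finite product of matrix rings over division rings.
\end{fact}

Note that $J(R)$ and these division rings are definable.

\begin{prop}\label{prop:ring}
Every homomorphism from a critical group $E$ to the group of units of a definable ring $R$ is trivial.
\end{prop}

\begin{proof}
Suppose not. The group $1+J(R)$ and groups of unitriangular matrices are nilpotent. So Fact \ref{fact:ring} gives a definable division ring $D$ and a finite dimensional right $D$-space $U$ on which $E$ acts linearly, irreducibly and non-trivially. We may assume that $R=\End_D(U)$ and $E\le R^\times$. In this proof, $C(\cdot)$ denotes the centralizer in $R$.

Let $F$ be as in Lemma \ref{lem:basic}(3). Put $S=C(C(F))$ and $k=S\cap C(F)$. These are definable subrings normalized by $E$, and $k$ is central in $S$.

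\begin{claim*}
Every definable commutative unital subring $K$ of $S$ which is normalized by $F$ is a field.
\end{claim*}

As $F$ is normal in $E$, the space $U$ is a direct sum of $F$-irreducible $D$-subspaces $U_i$, by Clifford's argument. The projections onto the $U_i$ lie in $C(F)$, so $K$ preserves each $U_i$. The subspace $J(K)U_i$ is $F$-invariant, and it is proper in $U_i$ because $J(K)$ is nilpotent. Hence $J(K)=0$, and $K$ is a finite product of fields.

This applies to $k$. The connected group $E$ fixes the finitely many idempotents of $k$, so irreducibility shows that $k$ is a field. For general $K$, the connected group $F$ fixes the idempotents of $K$. They therefore lie in $k$, and the claim follows.

By Proposition \ref{prop:field}, $E$ centralizes $k$. We have $Z(F)\subseteq k$ and $F$ is not central in $E$, so there is $x\in F\setminus Z(F)$. Let $K=C(C(k\cup\{x\}))$, a definable commutative subring of $S$. Since $F'\le Z(F)\subseteq k$, we have $x^f\in k^\times x$ for $f\in F$. So $F$ normalizes $K$, and $K$ is a field.

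The group $F$ acts on $K$ with non-trivial abelian image and with fixed field $k$. By Lemma \ref{lem:log}, the $E$-invariant $k$-space
\[
X=\{z\in S\mid z^f-z\in k\text{ for all }f\in F\}
\]
is larger than $k$. But $C(F)=C(f_1,\dots,f_n)$ for some $f_i\in F$, and the map $z\mapsto(z^{f_i}-z)_i$ embeds $X/k$ in $k^n$. So $E$ acts trivially on $X$ by Lemma \ref{lem:basic}(2). Then $X\subseteq S\cap C(F)=k$, a contradiction.
\end{proof}

The ring used in the next proof is a variant of Myasnikov's ring of scalars of a bilinear map \cite{My}.

\begin{cor}\label{cor:bil}
Let $E$ be critical and let $V,W$ be $E$-modules. Let $\beta$ be a definable biadditive map from $V\times W$ to a definable abelian group, with $\beta(ev,ew)=\beta(v,w)$ for all $e\in E$. Then $\beta((e-1)v,w)=0=\beta(v,(e-1)w)$ for all $e,v,w$.
\end{cor}

\begin{proof}
After dividing $V$ and $W$ by the kernels of $\beta$, we may assume that $\beta$ is non-degenerate. By symmetry it is enough to show that $E$ acts trivially on $V$.

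Let $R$ be the set of maps $\phi\colon V\to V$ which have an adjoint, that is, a map $\psi\colon W\to W$ with $\beta(\phi v,w)=\beta(v,\psi w)$ for all $v,w$. By non-degeneracy, $R$ is a subring of $\End(V)$ and adjoints are unique.

The chain condition gives $w_1,\dots,w_n\in W$ such that $v\mapsto(\beta(v,w_i))_i$ is injective. So $\phi$ is defined uniformly from the tuple $c=(\psi w_i)_i$: the element $\phi v$ is the unique $v'$ with $\beta(v',w_i)=\beta(v,c_i)$ for all $i$. It is a first order condition on $c\in W^n$ that this rule defines a total map with an adjoint. Hence $R$ is a definable ring.

Each $e\in E$ acts as a unit of $R$, with adjoint $e^{-1}$. Now apply Proposition \ref{prop:ring}.
\end{proof}

\begin{cor}\label{cor:two}
Let $E$ be critical. If $L$ is a normal subgroup with $L'\le Z(E)$, then $[L,E]$ is abelian. In particular, $E$ has a non-central abelian normal subgroup.
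\end{cor}

\begin{proof}
Let $E\le G$ with $G$ definable. Replacing $G$ by $C_G(C_G(E))$, we may assume that $Z(E)\le Z(G)$. By Lemma \ref{lem:env} in $G/Z(G)$, there is a definable group $H\ge LZ(G)$, normalized by $E$, with $H'\le Z(G)$. The commutator is an $E$-invariant biadditive map on $H/Z(G)$. Corollary \ref{cor:bil} gives $[H,E]\le Z(H)$, so $[L,E]$ is abelian.

If $F$ is as in Lemma \ref{lem:basic}(3), then $[F,E]$ is an abelian normal subgroup. It is not central, by Lemma \ref{lem:basic}(1).
\end{proof}

\section{Modules}\label{sec:modules}

To apply Lemma \ref{lem:AS} to a module, we need to know that the product appearing there does not vanish.

\begin{lem}\label{lem:nonzero}
Suppose a critical group $E$ acts non-trivially on an $E$-module $V$. Then there is a definable submodule $V_1$ on which $E$ acts non-trivially, with image $E_1$ say, such that
\[
(a_1-1)\cdots(a_r-1)V_1\neq0
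\]
whenever $A$ is an abelian normal subgroup of $E_1$ and $a_1,\dots,a_r\in A\setminus\{1\}$.
\end{lem}

\begin{proof}
Among the definable submodules with non-trivial action, choose $V_1$ with $C_E(V_1)$ maximal. This is possible by the chain condition. Let $G$ be a definable group of automorphisms of $V_1$ containing $E_1$. Put $V_0=C_{V_1}(E)$ and $\bar V=V_1/V_0\ne0$.

\begin{claim*}
A non-trivial abelian normal subgroup $N$ of $E_1$ has no non-zero fixed point in $\bar V$.
\end{claim*}

First, $C_{V_1}(N)$ is a definable submodule with a larger centralizer than $V_1$, so it equals $V_0$. Let $U/V_0=C_{\bar V}(N)$, and let
\[
N_1=\{a\in\widetilde N\mid (a-1)U\subseteq V_0\text{ and }(a-1)V_0=0\}.
\]
This is a definable abelian group which contains $N$ and is normalized by $E_1$. The map $(a,u)\mapsto(a-1)u$ from $N_1\times U$ to $V_0$ is biadditive and $E$-invariant. By Corollary \ref{cor:bil}, $(e-1)U\subseteq C_{V_1}(N)=V_0$ for all $e\in E$. So $U=V_0$ by Lemma \ref{lem:basic}(1), proving the claim.

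Now let $A$ be given. Let $Y$ be minimal among the non-zero groups $C_{\bar V}(B)$ with $B\le A$. Then $Y$ is definable and $A$-invariant. By minimality, each $a\in A$ either centralizes $Y$ or has $a-1$ injective on $Y$.

Let $N$ be the set of $a\in A$ such that $yay^{-1}$ centralizes $Y$ for generic $y\in E_1$. This is a normal subgroup of $E_1$. By Lemma \ref{lem:generic}, $N$ centralizes $y^{-1}Y$ for some $y$. So $N=1$ by the claim.

Hence, for $y$ generic over the $a_i$, each $ya_iy^{-1}-1$ is injective on $Y$. The product of these operators is non-zero on $\bar V$, and conjugating by $y$ gives the result.
\end{proof}

\begin{lem}\label{lem:order}
A generic element of a critical group has infinite order.
\end{lem}

\begin{proof}
Write $\nu_k(y)=1+y+\dots+y^{k-1}$, and consider the following statement.
\begin{itemize}
\item[$(*)_k$] There are a critical group $E$ and an $E$-module $V$ with non-trivial action such that $\nu_k(y)V=0$ for generic $y$.
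\end{itemize}

We first fix some notation. Let $E$ be critical and let $A$ be a non-central abelian normal subgroup (Corollary \ref{cor:two}). Regard $\widetilde A$ as an $E$-module under conjugation. Let $A_r$ be the set of $b\in\widetilde A$ with $\nu_r(y)b=0$ for $y$ generic over $b$. By Lemma \ref{lem:generic}, $A_r$ is a definable submodule killed by $\nu_r(y)$ for generic $y$. For $b\in A$, $y\in E$ and $i,j\ge0$, we have
\[
(yb^j)^i=y^ib_i^j,\qquad\text{where } b_i=b^{y^{i-1}}\cdots b^yb\ \text{ and }\ b_0=1.
\]
If $y$ is generic over $b$, then so is $yb^j$, and $b_r=1$ if and only if $b\in A_r$.

Suppose that $y^k=1$ for generic $y$. Then also $(yb)^k=1$, so $b_k=1$. Thus $A\le A_k$, and $(*)_k$ holds. It therefore suffices to refute $(*)_k$ for all $k\geq1$.

Take a witness with $k$ minimal. Clearly $k\ge2$. Replace $V$ and $E$ by $V_1$ and $E_1$ from Lemma \ref{lem:nonzero}, and choose $A$ in this group. For $b\in A$ and $y$ generic over $b$, we have in $\End(V)$
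\[
\sum_{i<k}y^ib_i^j=\nu_k(yb^j)=0\qquad(0\le j<k).
\]
The $b_i$ commute with each other. Multiplying on the right by the adjugate of the matrix $(b_i^j)$, we get $\prod_{l<i<k}(b_i-b_l)=0$. By Lemma \ref{lem:nonzero}, $b_i=b_l$ for some $l<i<k$. As $b_ib_l^{-1}=(b_{i-l})^{y^l}$, this gives $b\in A_{i-l}$.

So $A$ is covered by $A_1,\dots,A_{k-1}$. By B.~H.~Neumann's lemma, $A\cap A_r$ has finite index in $A$ for some $r<k$. The connected group $E$ centralizes $A/(A\cap A_r)$. If it also centralized $A_r$, then $A$ would be central by Lemma \ref{lem:basic}(1). Hence $A_r$ witnesses $(*)_r$, contrary to minimality.
\end{proof}

For an $E$-module $V$, let $[V,E]=\sum_{e\in E}(e-1)V$.

\begin{prop}\label{prop:surj}
Let $E$ be critical and $V$ an $E$-module, all defined over a small model $M$. If $y$ is generic over $M$ and $k\ne0$, then
\[
(y^k-1)V=[V,E].
\]
In particular, $[V,E]$ is $M$-definable, and $[[V,E],E]=[V,E]$.
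\end{prop}

\begin{proof}
As $y^{-1}$ is also generic, we may assume that $k>0$.

\begin{claim*}
In any $E$-module with non-trivial action there is $v\ne0$ which lies in the image of $y^k-1$ for $y$ generic over $v$.
\end{claim*}

Take $V_1$ and $E_1$ from Lemma \ref{lem:nonzero}, and a non-central abelian normal subgroup $A$ of $E_1$. Define
\[
U_0=V_1,\qquad U_{j+1}=\bigcap_{a\in A\setminus\{1\}}(a-1)U_j.
\]
By the chain condition each of these intersections is a finite one. So the $U_j$ form a descending chain of definable submodules. Moreover, $U_{j+1}$ contains $(a_1-1)\cdots(a_r-1)U_j$ for suitable $a_i\in A\setminus\{1\}$, as these operators commute. By induction and Lemma \ref{lem:nonzero}, every $U_j$ is non-zero. Also, by induction,
\begin{equation}\label{eq:U}
U_j\subseteq(c_1-1)\cdots(c_j-1)V_1\qquad\text{for all }c_1,\dots,c_j\in A\setminus\{1\}.
\end{equation}

Let $n_0$ be given by Lemma \ref{lem:AS} for a definable group of automorphisms of $V_1$ containing $E_1$, and let $N=n_0(n_0+1)/2$. Let $y\in E_1$ be generic and put $g=y^k$. The group $E_1/C_{E_1}(A)$ is critical, so by Lemma \ref{lem:order} there is $a\in A$ which does not commute with $g^{n_0!}$. Then the conjugates $a_m=g^{-m}ag^m$, for $0\le m\le n_0$, are distinct elements of $A$.

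Each factor $a_m-a_l$ in Lemma \ref{lem:AS} is therefore of the form $a_l(c-1)$ with $c\in A\setminus\{1\}$, and there are at most $N$ factors. By \eqref{eq:U} we get $U_N\subseteq(y^k-1)V_1$. Since $U_N$ is non-zero and does not depend on $y$, the claim follows.

Now let $W$ be the set of $v\in V$ which lie in $(y^k-1)V$ for $y$ generic over $Mv$. It is $E$-invariant, because the generic type is invariant under conjugation. By Lemma \ref{lem:generic}, $W$ is $M$-definable and $W\subseteq(y^k-1)V$ for every $y$ generic over $M$.

If $E$ acted non-trivially on $V/W$, the claim would give $v\notin W$ which lies in $(y^k-1)V+W=(y^k-1)V$ for $y$ generic over $Mv$. This contradicts the definition of $W$. Hence
\[
[V,E]\subseteq W\subseteq(y^k-1)V\subseteq[V,E].
\]
Finally, $[[V,E],E]$ is definable by what we have just proved, and $E$ acts trivially on $V/[[V,E],E]$ by Lemma \ref{lem:basic}(1).
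\end{proof}

\section{A generic conjugacy class}\label{sec:conj}

Let $E$ be critical. Choose a small model $M$ such that $E$ is an intersection of $M$-definable groups, and such that the union of the $M$-invariant solvable normal subgroups of $E$ is dense.

Such an $M$ exists. By the chain condition, for each formula $\varphi$ there is a finite subset of $\Rad(E)$ such that every $\varphi$-definable subgroup containing it contains $\Rad(E)$. By Lemma \ref{lem:env}, this finite set lies in a relatively definable solvable normal subgroup of $E$. We put the parameters of all these subgroups in $M$.

\begin{defn}
An element $u\in E$ is \emph{regular} if $(u-1)V=V$ for every $M$-definable $E$-module $V$ with $V=[V,E]$.
\end{defn}

\begin{prop}\label{prop:conj}
Any two regular elements are conjugate in $E$.
\end{prop}

\begin{proof}
By compactness, it suffices to show that they are conjugate in each $M$-definable group $G$ containing $E$ as a subgroup. Fix such a $G$.

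\begin{claim*}
Let $L$ be an $M$-invariant solvable normal subgroup of $E$. There is an $M$-definable subgroup $P\le G$, normalized by $E$, such that $[L,E]\le P$ and $uP\subseteq u^P$ for every regular $u$.
\end{claim*}

We use induction on the derived length of $L$. For $L=1$ take $P=1$. Otherwise let $P_1$ be the group obtained for $L'$, and use bars for images in $N_G(P_1)/P_1$. The group $\bar E$ is trivial or critical, and $\bar L'\le Z(\bar E)$. So $A=[\bar L,\bar E]$ is abelian by Corollary \ref{cor:two}.

Let $V=\widetilde A$, an $M$-definable $E$-module, and define $P$ by $P/P_1=[V,E]$. By Proposition \ref{prop:surj}, $P$ is $M$-definable and $[P/P_1,E]=P/P_1$. We have $[[L,E],E]\le P$. Applying Lemma \ref{lem:basic}(1) to the image of $E$ in $N_G(P)/P$, we get $[L,E]\le P$.

Let $u$ be regular and $x\in P$. On $P/P_1$ the map $w\mapsto[u,w]$ is the operator $1-u^{-1}$, which is onto. So there is $w\in P$ with $ux\in u^wP_1$. As $w$ normalizes $P_1$, we get $(ux)^{w^{-1}}\in uP_1\subseteq u^{P_1}$. Hence $ux\in u^P$, and the claim is proved.

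Let $H$ be the union of the groups $[L,E]$, for $L$ as in the claim. This is a directed union, so $H$ is a normal subgroup of $E$.

It is also dense. Indeed, let $K$ be a relatively definable subgroup containing $H$. We may assume that $K$ is normal, by intersecting its conjugates. Then each $L$ is central modulo $K$. By the choice of $M$, the group $E/K$ is abelian, so $K=E$.

If $u$ is regular, the claim shows that the definable set $u^G$ contains $uH$. By Lemma \ref{lem:dense}, it contains every element which is generic over $Mu$. So any two regular elements have a common conjugate in $G$.
\end{proof}

\begin{cor}\label{cor:config}
There are $y,u,u'\in E$, all conjugate to each other, such that $y\neq1$, $y^u=y^2$ and $y^{u'}=y^{-2}$.
\end{cor}

\begin{proof}
Let $y$ be generic over $M$. By Proposition \ref{prop:surj}, $y^k$ is regular for every $k\ne0$. Let $s\in\{2,-2\}$. By Proposition \ref{prop:conj}, there is $g\in E$ with $y^g=y^s$. It is enough to show that $g$ is regular.

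Let $V=[V,E]$ be an $M$-definable module. Apply Lemma \ref{lem:AS} to $g$ and $a=y$. Here $a_m=y^{s^m}$, so for $l<m$ the operator
\[
a_m-a_l=y^{s^l}\bigl(y^{s^m-s^l}-1\bigr)
\]
is onto. Therefore $(g-1)V=V$.
\end{proof}

We now show that no stable group contains such elements. The first step is a comparison of $g$ with $g^2$, in the spirit of Reineke's argument for minimal groups \cite{Re}.

\begin{lem}\label{lem:root}
Let $G$ be a definable group and let $g\in G$ be conjugate to $g^2$. Then every definable subgroup $B$ containing $g^2$ contains $g$.
\end{lem}

\begin{proof}
Let $g^w=g^2$, and let $D$ be the intersection of the conjugates of $B$ which contain $g^2$. Then $D^{w^{-1}}$ is the intersection of those which contain $g$, so $D\le D^{w^{-1}}$. By the chain condition the two groups are equal. Hence $g\in D\le B$.
\end{proof}

\begin{lem}\label{lem:noconfig}
Let $y,u,u'$ be conjugate elements of a definable group $G$, with $y^u=y^2$ and $y^{u'}=y^{-2}$. Then $y=1$.
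\end{lem}

\begin{proof}
If $c$ commutes with $y^2$, then it commutes with $y$, by Lemma \ref{lem:root} applied to $C_G(c)$. So $C_G(y)=C_G(y^{\pm2})$, and both $u$ and $u'$ normalize the abelian group $Z(C_G(y))$. Therefore
\[
A=\{a\in Z(C_G(y))\mid a^u=a^2\text{ and }a^{u'}=a^{-2}\}
\]
is a definable subgroup containing $y$. It satisfies $A^u\le A$ and $A^{u'}\le A$, so $u$ and $u'$ normalize it.

Write $u=y^w$ and put $D=A^w\cap N_G(A)$. Then $u\in D$, and every element of $D$ is conjugate in $G$ to its square. Consider the definable subgroup $B=DC_G(A)$.

Both $u^2$ and $u'^2$ act on $A$ as $a\mapsto a^4$, so $u'^2\in B$. As $u'$ is conjugate to $y$, it is conjugate to its own square, and Lemma \ref{lem:root} gives $u'\in B$. So some $d\in D$ acts on $A$ as $a\mapsto a^{-2}$.

The element $z=du^{-1}$ of $D$ inverts $A$, so $z^2\in C_G(A)$. By Lemma \ref{lem:root} again, $z\in C_G(A)$. Thus $y=y^{-1}$. Since $y$ is conjugate to $y^2$, we conclude that $y=1$.
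\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A critical group lies in a definable group by Fact \ref{fact:td}. So Corollary \ref{cor:config} and Lemma \ref{lem:noconfig} show that critical groups do not exist. The theorem follows from Proposition \ref{prop:exist}.
\end{proof}

\section{Consequences and examples}\label{sec:cons}

No saturation is assumed in the following corollary.

\begin{cor}\label{cor:main}
Let $G$ be a stable group.
\begin{enumerate}
\item Every locally solvable subgroup of $G$ is solvable. So is every subgroup having an ascending series with locally solvable factors.
\item The radical of any subgroup $S\le G$ is solvable and relatively definable in $S$. In particular, $\Rad(G)$ is solvable and definable.
\item Every solvable subgroup lies in a maximal solvable subgroup, and the maximal ones are defined by instances of a single formula.
\item There is $N<\omega$ such that a subset $X$ of $G$ generates a solvable subgroup if and only if every subset of $X$ of size at most $N$ does.
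\end{enumerate}
\end{cor}

\begin{proof}
Let $d$ be as in Theorem \ref{thm:main}.

(1) Having derived length at most $d$ can be checked on finitely generated subgroups. This gives the first assertion, and the second follows by transfinite induction.

(2) The radical is solvable by (1). Lemma \ref{lem:env} puts it in a definable solvable group normalized by $S$, whose trace on $S$ must be $\Rad(S)$.

(3) Use (1), Zorn's lemma and Lemma \ref{lem:env}.

(4) For $Y\subseteq G$, let $h(Y)$ be the intersection of the maximal solvable subgroups containing $Y$, with $h(Y)=G$ if there are none. By (3) and the chain condition, there is $N$ bounding the length of chains of such groups. Choose $x_1,x_2,\dots\in X$ with $x_{i+1}\notin h(\{x_1,\dots,x_i\})$ for as long as possible. This yields $Y\subseteq X$ with $|Y|\le N$ and $X\subseteq h(Y)$. If $\langle Y\rangle$ is solvable, then so is $h(Y)$.
\end{proof}

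\begin{rem}
By Fact \ref{fact:td}, the theorem and the corollary also hold for type definable groups in stable theories, with relative definability in place of definability.
\end{rem}

Two known examples show that the natural weaker hypotheses do not suffice for Theorem \ref{thm:main}.

\begin{example}\label{exa:free}
Let $G$ be the free product, over all $d$, of the free solvable groups of rank $2$ and derived length $d$. In a free solvable group the centralizer of each non-trivial element is abelian \cite{Ma}, and this property passes to free products. So a chain of centralizers in $G$ has at most three members, while $G$ has solvable subgroups of every derived length.
\end{example}

\begin{example}
Let $\ell$ be an odd prime and let $G$ be a non-principal ultraproduct of the groups $\SL_2(\mathbb Z/\ell^n\mathbb Z)$; compare \cite{MT}. It is interpretable in an ultrapower of $\mathbb Q_\ell$, so its theory is dependent. For each $c$, the congruence subgroups of level $\ell^{\lceil n/c\rceil}$ give a nilpotent normal subgroup of $G$. Its derived length tends to infinity with $c$, so $\Rad(G)$ is not solvable.
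\end{example}

Our proof uses an ultraproduct and gives no value for $d$.

\begin{question}
Can $d$ be bounded explicitly in terms of the ladder indices of finitely many formulas? Does Theorem \ref{thm:main} hold for groups definable in simple theories?
\end{question}

\end{document}
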